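\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{introgeod}{Theorem \ref{geod}}
\newtheorem*{introsub}{Theorem \ref{sub}}
\newtheorem*{introcc}{Theorem \ref{cc}}
\newtheorem*{introkey}{Lemma \ref{key}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}

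\title{Morse Geodesics and Stable Subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge 3$. We show that Morse geodesics in $\Out(F_n)$ project to parametrized quasi-geodesics in the free splitting graph. Every stable subgroup quasi-isometrically embeds in this graph, which answers a question of Aougab, Durham and Taylor. We also show that Morse subgroups of infinite index are stable, and that a subgroup is convex cocompact if and only if it is Morse and its infinite order elements are fully irreducible. The proofs combine the convergence dynamics on the Morse boundary with a family of retractions of the spine of Outer space.
\end{abstract}

\maketitle

\section{Introduction}

Many groups which are not hyperbolic have some directions in which they look hyperbolic. There are two common ways to find such directions. One is intrinsic: we look for Morse geodesics in the Cayley graph. This leads to the Morse boundary of Charney--Sultan \cite{CS} and Cordes \cite{Cordes}, and to the stable subgroups of Durham--Taylor \cite{DuT}. The other is to let the group act on a hyperbolic graph and to look for geodesics which make definite progress there.

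For a mapping class group the two ways agree. Durham and Taylor \cite{DuT} proved that a finitely generated subgroup is stable exactly when it quasi-isometrically embeds in the curve graph. Abbott, Behrstock and Durham \cite{ABD} extended this to hierarchically hyperbolic groups. Kim \cite{Kim} and Russell--Spriano--Tran \cite{RST1} proved that Morse subgroups of infinite index in a mapping class group are stable. These arguments depend on the distance formula and on quasi-geodesics in the group which project well to the curve graph.

The group $\Out(F_n)$ acts on two hyperbolic analogues of the curve graph, the free factor graph $\cF$ \cite{BF} and the free splitting graph $\cS$ \cite{HM1}. A finitely generated subgroup is called \emph{convex cocompact} if its orbit map to $\cF$ is a quasi-isometric embedding. Such subgroups were studied in \cite{DoT,HH2}. Algom-Kfir \cite{AK} proved that fully irreducible elements are Morse, and Aougab, Durham and Taylor \cite{ADT} proved that convex cocompact subgroups are stable. In the other direction, they asked whether every stable subgroup quasi-isometrically embeds in $\cS$. The methods used for surfaces do not apply here. No distance formula is available, and folding paths, which project well to $\cS$, need not be quasi-geodesics in the group \cite{QR}.

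In this paper we give a positive answer, for individual geodesics as well as for subgroups. We assume throughout that $n\ge 3$.

\begin{introgeod}
Fix a Cayley graph of $\Out(F_n)$ and an orbit map to $\cS$. For every Morse gauge $N$ there is a constant $C$ such that every $N$-Morse geodesic is sent to a $(C,C)$-quasi-geodesic in $\cS$.
\end{introgeod}

It follows that the Morse boundary of $\Out(F_n)$ injects continuously into $\partial\cS$, and that every Morse element has a filling attracting lamination. For subgroups we do not need to assume stability in advance.

\begin{introsub}
Let $H\le\Out(F_n)$ be a Morse subgroup of infinite index. Then the orbit map $H\to\cS$ is a quasi-isometric embedding and $H$ is stable. In particular, every stable subgroup of $\Out(F_n)$ quasi-isometrically embeds in $\cS$.
\end{introsub}

This gives a counterpart for $\Out(F_n)$ of the theorem of Durham and Taylor.

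\begin{introcc}
For a subgroup $H\le\Out(F_n)$ the following are equivalent:
\begin{enumerate}
\item $H$ is convex cocompact.
\item $H$ is stable and its infinite order elements are fully irreducible.
\item $H$ is Morse and its infinite order elements are fully irreducible.
\end{enumerate}
\end{introcc}

The starting point is Liu's theorem \cite{Liu} that a sequence of isometries escaping in a Morse direction acts on the Morse boundary as in a convergence group. We use it to show that a Morse geodesic cannot stay long near the stabilizer of a free splitting.

To pass from one splitting to all of $\cS$, we work in the spine $X$ of Outer space. To each vertex $\sigma$ of $\cS$ we attach a function $m_\sigma$ on $X$. Each level set of $m_\sigma$ lies near a coset of a splitting stabilizer. Hence, near a Morse geodesic, $m_\sigma$ has a coarsely unique maximum point. The next lemma implies that this point moves a bounded distance when $\sigma$ moves along an edge of $\cS$.

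\begin{introkey}[Key Lemma]
Let $\sigma,\sigma'$ be adjacent vertices of $\cS$ and let $t,t'\le\frac12$. Put $K=\{m_\sigma\ge t\}$ and $K'=\{m_{\sigma'}\ge t'\}$. There are $1$-Lipschitz retractions $\rho:X\to K$ and $\rho':X\to K'$ and a function $\iota:X\to\bbN$ such that:
\begin{enumerate}
\item $d(\rho(u'),\rho'(u))\le d(u,u')$ for all $u\in K$ and $u'\in K'$.
\item $\iota(\rho(u))<\iota(u)$ if $u\notin K$, and $\iota(\rho'(u))<\iota(u)$ if $u\notin K'$.
\end{enumerate}
\end{introkey}

The retractions come from an algebraic form of the sphere surgery of Hatcher \cite{Hat} and Hatcher--Vogtmann \cite{HV}. For $t=\frac12$ we recover the Lipschitz retractions onto splitting stabilizers of Handel--Mosher \cite{HM0}; see also \cite{HH1}. What we add are the intermediate retractions and inequality (1).

The paper is arranged as follows. Section 2 contains background on Morse subsets and free splittings. In Section 3 we bound the overlap of Morse geodesics and Morse subgroups with splitting stabilizers. In Section 4 we develop surgery on the spine. In Section 5 we prove the Key Lemma and deduce the three theorems.

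\section{Preliminaries}

We write $F=F_n$ and $G=\Out(F)$. The group $G$ is finitely generated and virtually torsion-free. Graphs carry their path metrics, and subsets and maps of graphs are understood on vertices. The closed $r$-neighborhood of $Y$ is denoted by $\cN_r(Y)$.

\subsection{Morse subsets and Morse subgroups}

\begin{defn}[Morse subsets]
Let $N:[1,\infty)\times[0,\infty)\to[0,\infty)$ be a function, called a \emph{Morse gauge}. A subset $Y$ is \emph{$N$-Morse} if each $(\lambda,\epsilon)$-quasi-geodesic with endpoints in $Y$ lies in $\cN_{N(\lambda,\epsilon)}(Y)$.
\end{defn}

Quasi-isometries send Morse subsets to Morse subsets, with a controlled change of gauge.

\begin{defn}[Morse and stable subgroups]
A subgroup $H$ of a finitely generated group is \emph{Morse} if it is a Morse subset of a Cayley graph. It is \emph{stable} if it is finitely generated and undistorted, and the geodesics between its elements are Morse with a common gauge.
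\end{defn}

Morse subgroups are also called strongly quasiconvex.

\begin{thm}[\cite{Tran}]\label{tran}
Let $H$ be a Morse subgroup of a finitely generated group.
\begin{enumerate}
\item $H$ is finitely generated and undistorted.
\item $H$ has finite height: there is a bound on the number of distinct cosets $x_iH$ for which $\bigcap_i x_iHx_i^{-1}$ is infinite.
\item The intersection of $H$ with another Morse subgroup is Morse.
\end{enumerate}
Moreover, a subgroup is stable if and only if it is Morse and hyperbolic.
\end{thm}

\subsection{Dynamics on the Morse boundary}

Let $Z$ be a proper geodesic space with basepoint $x_0$. Its Morse boundary $\partial_MZ$ is the set of asymptotic classes of Morse rays, with the direct limit topology of \cite{Cordes}. Two distinct points of $\partial_MZ$ are joined by a Morse geodesic line, and limits of sequences in $\partial_MZ$ are unique \cite{Cordes}, \cite[Section 5]{Liu}.

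For a sequence $x_j\in Z$ going to infinity, we write $x_j\to p$ if the geodesics $[x_0,x_j]$ have a common Morse gauge and all their limit rays represent $p$. By the Arzel\`a--Ascoli theorem, the first condition alone gives a convergent subsequence.

\begin{thm}[{\cite[Lemma 6.9, Theorems 6.6 and 4.6]{Liu}}]\label{liu}
Let $Z$ be as above.
\begin{enumerate}
\item Let $g_j$ be isometries with $g_jx_0\to p$ and $g_j^{-1}x_0\to p'$. Then $g_jq\to p$ for all $q\in\partial_MZ\setminus\{p'\}$. More generally, if $Q\subset\partial_MZ\setminus\{p'\}$ is compact and $U$ is a neighborhood of $p$, then $g_jQ\subset U$ for all large $j$.
\item In a group acting geometrically on $Z$, an infinite order element fixes a point of $\partial_MZ$ if and only if it is a Morse element.
\end{enumerate}
\end{thm}

In \cite{Liu} the statement about $Q$ is made for a subsequence. Applying it to every subsequence gives the form above.

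\subsection{Free splittings and the spine}

Two clopen subsets $h,k$ of the Cantor set $\partial F$ \emph{cross} if the four sets $h\cap k$, $h\cap k^c$, $h^c\cap k$, $h^c\cap k^c$ are nonempty. Otherwise they are \emph{nested}.

Given $h$ and $k$, only finitely many $F$-translates of $k$ cross $h$. Indeed, each clopen set is a union of boundaries of complementary components of some finite subtree of the Cayley tree, and two clopen sets with disjoint subtrees are nested.

A \emph{free splitting} is a minimal action of $F$ on a simplicial tree $S$ which has at least one edge, trivial edge stabilizers and no vertex of valence two. Each side of an edge determines a \emph{half-space} in $\partial F$, namely the limit set of those elements of $F$ which send a base vertex into that side. The two half-spaces of an edge are complementary nonempty clopen sets.

We identify a free splitting with its set of half-spaces and use the following standard dictionary; see \cite[Chapter II]{DD} and \cite{Gui}. A nonempty family of proper nonempty clopen sets is a free splitting if and only if it is $F$-invariant, closed under complements, pairwise nested, and has finitely many $F$-orbits. Collapsing edges corresponds to passing to a subfamily. The action on the tree is free if and only if the half-spaces separate the points of $\partial F$.

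\begin{defn}[The spine and the free splitting graph]
The vertices of the graph $X$ are the free splittings on which $F$ acts freely. Two of them are adjacent if one properly contains the other. The vertices of $\cS$ are the free splittings with one orbit of edges. Distinct vertices $\sigma,\sigma'$ are adjacent if $\sigma\cup\sigma'$ is a free splitting.
\end{defn}

The graph $X$ is the $1$-skeleton of the spine of Outer space. It is connected and locally finite, and $G$ acts on it geometrically \cite{CV}. We write $d$ for its metric. The graph $\cS$ is connected and hyperbolic \cite{HM1}.

For each $u\in X$ choose a vertex $\pi(u)$ of $\cS$ with $\pi(u)\subset u$. The map $\pi:X\to\cS$ is $1$-Lipschitz and coarsely equivariant.

For $\sigma\in\cS$ let $P_\sigma\le G$ be its stabilizer, and put
\[
X_\sigma=\{u\in X\mid u\cup\sigma\text{ is a free splitting}\}.
\]
This set is nonempty. If $u\in X_\sigma$, then $u\cup\sigma$ is $u$ or a neighbor of $u$. So each $u$ lies in only finitely many sets $X_\sigma$. Hence there are finitely many $G$-orbits of pairs $(u,\sigma)$ with $u\in X_\sigma$, and $P_\sigma$ has finitely many orbits in $X_\sigma$.

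\section{Basic properties of Morse subsets}

The first lemma says that it is expensive to avoid a Morse subset. The proof by reweighting edges is taken from \cite[Section 3.4]{OTY}.

\begin{lem}\label{weight}
Let $Y$ be an $N$-Morse subset of a connected locally finite graph. Let $\lambda\ge1$ and $r=N(\lambda,2)$. Call an edge \emph{near} if both of its endpoints lie in $\cN_r(Y)$.
\begin{enumerate}
\item If a path of length $\ell$ joins $y,y'\in Y$ and traverses near edges $\ell_0$ times, then $d(y,y')\le\ell_0+\ell/\lambda$.
\item If a path of length $\ell$ joins $w$ to $w'$ and has no interior vertex in $\cN_r(Y)$, then
\[
d(w,w')\le \ell/\lambda+2d(w,Y)+2d(w',Y)+1.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Give weight $1$ to near edges and weight $1/\lambda$ to the others. Let $\beta$ be a path of least weight from $y$ to $y'$. The weight of a subpath of $\beta$ is at most the distance between its endpoints, so its length is at most $\lambda$ times this distance. Thus $\beta$ is a $(\lambda,2)$-quasi-geodesic and all its edges are near. Its weight is therefore at least $d(y,y')$. This proves (1).

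For (2) we may assume $\ell\ge2$, so the path has no near edge. Extend it at both ends by shortest paths to $Y$ and apply (1).
\end{proof}

A \emph{transvection} is an element of $G$ which, in some basis $x_1,\dots,x_n$ and for some $i\ne j$, sends $x_i$ to $x_ix_j$ or to $x_jx_i$ and fixes the other basis elements. The maps $x_1\mapsto x_1x_2$ and $x_1\mapsto x_3x_1$ generate a copy of $\bbZ^2$. Since a Morse element has virtually cyclic centralizer, no power of a transvection is Morse.

\begin{lem}\label{comm}
For every $\sigma\in\cS$ there are transvections $\tau,\tau'$ and a finite index subgroup $P^0_\sigma\le P_\sigma$ such that $\tau$ commutes with $g\tau'g^{-1}$ for all $g\in P_\sigma^0$.
\end{lem}

\begin{proof}
Suppose $\sigma$ is a splitting $A*B$ where both factors have rank at least two. Let $P_\sigma^0$ be the image of $\Aut(A)\times\Aut(B)$, and choose $\tau\in\Aut(A)$ and $\tau'\in\Aut(B)$.

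Otherwise $\sigma$ has a vertex group $A$ with $F=A*\langle x\rangle$. Every element of $P_\sigma$ has a representative which preserves $A$ and sends $x$ into $Ax^{\pm1}A$. Let $P_\sigma^0$ consist of those with exponent $+1$. Choose a basis element $a$ of $A$. Let $\tau$ and $\tau'$ be the identity on $A$, with $\tau(x)=ax$ and $\tau'(x)=xa$. For $g\in P_\sigma^0$, the element $g\tau'g^{-1}$ is represented by a map which is the identity on $A$ and sends $x$ into $xA$. So it commutes with $\tau$.
\end{proof}

This relation is incompatible with the dynamics of a sequence which escapes in a Morse direction.

\begin{prop}\label{overlap1}
For every Morse gauge $N$ and every $r\ge0$ there is a constant $b$ such that $\diam(\cN_r(\gamma)\cap X_\sigma)\le b$ for all $N$-Morse geodesics $\gamma$ in $X$ and all $\sigma\in\cS$.
\end{prop}

\begin{proof}
Suppose not. Then there are $N$-Morse geodesics $\gamma_j$, splittings $\sigma_j$ and points $u_j,u_j'\in\cN_r(\gamma_j)\cap X_{\sigma_j}$ with $d(u_j,u_j')\to\infty$. After translating and passing to a subsequence, we may assume that $\sigma_j=\sigma$, that $u_j=x_0$, and that $u_j'=g_ju'$ with $u'$ fixed and $g_j\in P_\sigma^0$. The points $x_0$ and $g_jx_0$ are uniformly close to $\gamma_j$, so the geodesics $[x_0,g_jx_0]$ have a common Morse gauge \cite[Lemmas 3.1 and 3.2]{Liu}. Passing to a further subsequence, we have $g_jx_0\to p$ and $g_j^{-1}x_0\to p'$ for some $p,p'\in\partial_MX$.

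Let $\tau,\tau'$ be as in Lemma \ref{comm}, and put $s_j=g_j\tau'g_j^{-1}$. By Theorem \ref{liu}(2), nonzero powers of $\tau$ and $\tau'$ have no fixed point in $\partial_MX$.

We claim that $s_jq\to p$ for every $q\ne p$. By Theorem \ref{liu}(1) we have $g_j^{-1}q\to p'$. So $\tau'g_j^{-1}q\to\tau'p'\ne p'$. A tail of this sequence, together with its limit, is a compact set which misses $p'$. A second application of Theorem \ref{liu}(1) proves the claim.

Apply the claim to $\tau p$ and to $\tau^2p$. Since $\tau$ commutes with $s_j$,
\[
\tau p=\lim_j\tau s_j(\tau p)=\lim_j s_j(\tau^2p)=p.
\]
This is a contradiction.
\end{proof}

The geodesics of a Morse subgroup are not known in advance to be Morse. In the next proof, finite sets of cosets take the place of fixed points on the boundary.

\begin{prop}\label{overlap2}
Let $H\le G$ be a Morse subgroup of infinite index and let $x_0\in X$. For every $r\ge 0$ there is a constant $b$ such that $\diam(\cN_r(Hx_0)\cap X_\sigma)\le b$ for all $\sigma\in\cS$.
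\end{prop}

\begin{proof}
For $g\in G$ of infinite order, let $\cC(g)$ be the set of points of $G/H$ with finite $\langle g\rangle$-orbit. This set is finite by Theorem \ref{tran}(2), and $\cC(xgx^{-1})=x\cC(g)$. If $g$ and $g'$ have infinite order and commute, then $g'$ permutes the finite set $\cC(g)$. So $\cC(g)\subset\cC(g')$, and by symmetry the two sets are equal.

We first show that $\cC(\tau)=\emptyset$ for every transvection $\tau$. Fix a basis. The map $x_i\mapsto x_ix_j$ commutes with $x_i\mapsto x_lx_i$ for $l\ne i$, and with $x_l\mapsto x_lx_j$ for $l\neq i,j$. Since $n\ge3$, all transvections in this basis have the same set $\cC$. They generate a subgroup of index two in $G$, which preserves this finite set. As $H$ has infinite index, the set is empty.

Next we show that $H\cap P_\sigma$ is finite for every $\sigma$. If not, there is an element $g\in H\cap P_\sigma^0$ of infinite order. Then $\cC(g)\neq\emptyset$. Let $L$ be its setwise stabilizer. The group $L$ contains $g$ and contains no transvection. It is Morse, because it has a finite intersection of conjugates of $H$ as a finite index subgroup. If $xg^jx^{-1}\in L$ with $j\ne0$, then $\cC(g)\subset\cC(xgx^{-1})=x\cC(g)$, and so $x\in L$. Therefore
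\begin{equation}\label{cosets}
\text{for } x\notin L, \text{ the cosets } Lxg^j,\ j\in\bbZ,\text{ are pairwise distinct.}
\end{equation}

Take $\tau,\tau'$ from Lemma \ref{comm}, and use a Cayley graph whose generators include $g,\tau,\tau'$. Fix $\lambda\ge1$. Let $r_\lambda$ be the radius given by Lemma \ref{weight} for $L$, and let $B$ be the number of vertices in a ball of that radius. By \eqref{cosets}, for $x\notin L$ the set $x\langle g\rangle$ has at most $B$ points in $\cN_{r_\lambda}(L)$. For $j>0$, the relation
\[
g^j=\tau\, g^j\,\tau'\,g^{-j}\,\tau^{-1}\,g^j\,\tau'^{-1}
\]
gives a path of length $3j+4$ from $1$ to $g^j$. Its interior vertices run in turn along $\tau\langle g\rangle$, $\tau g^j\tau'\langle g\rangle$ and $g^j\tau'\langle g\rangle$. The elements $\tau$ and $g^j\tau'$ are not in $L$. By \eqref{cosets}, $\tau g^j\tau'$ lies in $L$ for at most one $j$. So for large $j$, Lemma \ref{weight}(1) gives
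\[
|g^j|\le 3B+2+(3j+4)/\lambda.
\]
Since $\lambda$ is arbitrary, $|g^j|/j\to0$. But infinite cyclic subgroups of $G$ are undistorted \cite{Ali}. Hence $H\cap P_\sigma$ is finite.

Finally, suppose that $\cN_r(Hx_0)\cap X_\sigma$ is infinite. Then it contains distinct points $g_jw=p_jw'$ with $w,w'$ fixed, $g_j\in H$ and $p_j\in P_\sigma$. By properness we may assume that $g_j^{-1}p_j$ is constant. This gives infinitely many elements $g_jg_1^{-1}=p_jp_1^{-1}$ of $H\cap P_\sigma$, which is impossible. So each of these intersections is finite. Only finitely many $H$-orbits of splittings $\sigma$ give a nonempty intersection, and the proposition follows.
\end{proof}

\section{Surgery on the spine}

In this section $S$ is a fixed free splitting. We say that a clopen set crosses an edge of $S$ if it crosses the half-spaces of that edge. A clopen set crosses only finitely many edges.

\subsection{Cutting rules}

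\begin{defn}[Cutting rules]
A \emph{cutting rule} $\chi$ assigns to each unoriented edge $f$ of $S$ a family $\chi_f$ of clopen sets crossing $f$, such that:
\begin{enumerate}
\item[(a)] $\chi_{gf}=g\chi_f$ for all $g\in F$.
\item[(b)] If $h\in\chi_f$, then $h^c\notin\chi_f$.
\item[(c)] If $h\in\chi_f$, and $k\subset h$ is a clopen set crossing $f$, then $k\in\chi_f$.
\end{enumerate}
The edge $f$ is a \emph{cut} for $h$ if $h\in\chi_f$ or $h^c\in\chi_f$.
\end{defn}

In the language of sphere systems, a crossing is a circle of intersection. A cutting rule selects disks in the spheres of $S$ along which to do surgery, and (c) says that a disk inside a selected disk is selected. We will not use this picture in the proofs.

For a vertex $v$ and an edge $f$ of $S$, let $W_v(f)$ be the half-space of $f$ on the side away from $v$. Given $\xi\in\partial F$, the edges $f$ with $\xi\in W_v(f)$ form a path starting at $v$, which may be empty or infinite. We call it the path from $v$ to $\xi$.

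\begin{defn}[Pieces]
Let $\chi$ be a cutting rule and let $h$ be clopen. The \emph{piece} $h_v$ is defined as follows. If the path from $v$ to $\xi$ contains no cut for $h$, then $\xi\in h_v$ if and only if $\xi\in h$. Otherwise let $f$ be the first cut on this path. Then $\xi\in h_v$ if and only if $h^c\in\chi_f$.
\end{defn}

Thus $h_v$ is obtained from $h$ by adding or removing finitely many disjoint half-spaces of $S$. It is clopen, and we have $(h^c)_v=(h_v)^c$ and $(gh)_{gv}=g(h_v)$. Deleting the open cuts for $h$ divides $S$ into finitely many subtrees, and $h_v$ depends only on the subtree containing $v$. If $f$ is not a cut for $h$, we write $h_f$ for the piece at either endpoint of $f$.

We say that a set is \emph{constant} on $W$ if it contains $W$ or misses $W$.

\begin{lem}\label{nested}
Let $h,k$ be clopen sets.
\begin{enumerate}
\item If $h$ and $k$ are nested, then so are $h_v$ and $k_w$ for all vertices $v,w$.
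\item If $k\subset h$, both sets cross an edge $f$, and $f$ is a cut for neither, then $k_f\subset h_f$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with a claim. \emph{Suppose $h\cap k=\emptyset$ and $h_v\cap k_v\ne\emptyset$. Then, up to exchanging $h$ and $k$, there is a cut $f_0$ for $h$ such that $k\subset W_v(f_0)$ and $k_v\subset W_v(f_0)\subset h_v$.}

Take $\xi\in h_v\cap k_v$. Since $\xi\notin h\cap k$, the path from $v$ to $\xi$ contains a cut for $h$ or $k$. Let $f_0$ be the first one, say a cut for $h$, and put $W=W_v(f_0)$. As $\xi\in h_v$, we have $h^c\in\chi_{f_0}$ and $W\subset h_v$. If $k$ crossed $f_0$, then (c) would give $k\in\chi_{f_0}$, and so $\xi\notin k_v$. Hence $k$ does not cross $f_0$. Since $k^c$ contains $h$, it meets both $W$ and $W^c$. So either $k\cap W=\emptyset$ or $k\subset W$. In the first case $k$ crosses no edge beyond $f_0$, and again $\xi\notin k_v$. Thus $k\subset W$. Every edge crossed by $k$ then lies beyond $f_0$, so $k_v\subset W$. This proves the claim.

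For (1), we may assume $h\cap k=\emptyset$ after passing to complements. Consider the subtree of $v$ determined by the cuts for $h$, and the subtree of $w$ determined by the cuts for $k$. If they share a vertex, we may take $v=w$ and apply the claim. Otherwise, on the segment from $v$ to $w$, the first cut $f$ for $h$ comes no later than the last cut $f'$ for $k$. Then $h_v$ is constant on $W_v(f)$, the set $k_w$ is constant on $W_w(f')$, and these two half-spaces cover $\partial F$. So $h_v$ and $k_w$ are nested.

For (2), let $v$ be an endpoint of $f$. Every half-space $W_v(f_0)$ is contained in a half-space of $f$, so it contains neither $k$ nor $h^c$. The claim, applied to $k$ and $h^c$, gives $k_v\cap(h^c)_v=\emptyset$.
\end{proof}

\begin{lem}\label{pieces}
Let $h$ be a clopen set.
\begin{enumerate}
\item If $h_v$ crosses an edge $f$, then $h$ crosses $f$, the edge $f$ is not a cut for $h$, and $h_v=h_f$.
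\item If $h$ separates two points of $\partial F$, then so does some piece of $h$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $f$ is a cut, or is separated from $v$ by a cut, then $h_v$ is constant on $W_v(f)$. So $f$ lies in the subtree of $v$ and $h_v=h_f$. Suppose $h$ is constant on a half-space $W$ of $f$. Then $h$ crosses no edge on that side of $f$, so $h_f$ agrees with $h$ on $W$. This is impossible because $h_f$ crosses $f$.

(2) Let $V$ contain one vertex from each of the subtrees determined by the cuts for $h$. Fix $\xi$. There is one subtree from which the path to $\xi$ contains no cut. Sending each other subtree to the first cut on its path to $\xi$ is a bijection onto the set of cuts. Hence
\[
\sum_{v\in V}\mathbf 1_{h_v}(\xi)=\mathbf 1_h(\xi)+\#\{f\mid h^c\in\chi_f\}.
\]
The last term does not depend on $\xi$, and (2) follows.
\end{proof}

\subsection{The surgery map}

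For $u\in X$ define
\[
\Phi_\chi(u)=\{h_v\mid h\in u,\ v\text{ a vertex of }S\}\setminus\{\emptyset,\partial F\}.
\]
Choose one edge in each $F$-orbit of edges of $S$. Let $\iota(u)$ be the number of pairs $(h,f)$ such that $h\in u$ crosses the chosen edge $f$. This number is finite.

\begin{prop}\label{surgery}
For every cutting rule $\chi$, the map $\Phi_\chi:X\to X$ is well defined and $1$-Lipschitz. If no half-space of $u$ has a cut, then $\Phi_\chi(u)=u$. Otherwise $\iota(\Phi_\chi(u))<\iota(u)$.
\end{prop}

\begin{proof}
The family $\Phi_\chi(u)$ is $F$-invariant and closed under complements. It has finitely many orbits, since each half-space has finitely many pieces. It is nested by Lemma \ref{nested}(1), and it separates points by Lemma \ref{pieces}(2). So it is a vertex of $X$. If $u\subset u'$, then $\Phi_\chi(u)\subset\Phi_\chi(u')$. Hence $\Phi_\chi$ is $1$-Lipschitz.

A set with no cut is its own only piece. By Lemma \ref{pieces}(1), each half-space of $\Phi_\chi(u)$ crossing $f$ has the form $h_f$, where $h\in u$ crosses $f$ and $f$ is not a cut for $h$. If some half-space of $u$ has a cut, then by (a) one of them has a cut among the chosen edges. This gives the strict inequality.
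\end{proof}

\section{Morse subsets and the free splitting graph}

We now state the main results. Their proofs occupy the subsections below.

\begin{thm}\label{geod}
Fix a Cayley graph of $\Out(F_n)$ and an orbit map to $\cS$. For every Morse gauge $N$ there is a constant $C$ such that every $N$-Morse geodesic is sent to a $(C,C)$-quasi-geodesic in $\cS$.
\end{thm}

\begin{cor}\label{boundary}
The orbit map induces a continuous equivariant injection $\partial_M\Out(F_n)\to\partial\cS$. Every Morse element of $\Out(F_n)$ is loxodromic on $\cS$ and has a filling attracting lamination.
\end{cor}

\begin{proof}
By Theorem \ref{geod}, the $N$-Morse rays based at $1$ become uniform quasi-geodesic rays in the hyperbolic graph $\cS$. Asymptotic rays have the same endpoint in $\partial\cS$, and rays which stay close for a long time have nearby endpoints. So the map is well defined and continuous on each stratum, hence on the direct limit. It is injective because two distinct points are joined by a Morse line, whose image is a quasi-geodesic line.

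Theorem \ref{geod} also shows that a Morse element is loxodromic. By \cite{HM2}, the loxodromic elements for $\cS$ are exactly those with a filling attracting lamination.
\end{proof}

\begin{thm}\label{sub}
Let $H\le\Out(F_n)$ be a Morse subgroup of infinite index. Then the orbit map $H\to\cS$ is a quasi-isometric embedding and $H$ is stable. In particular, every stable subgroup of $\Out(F_n)$ quasi-isometrically embeds in $\cS$.
\end{thm}

\begin{thm}\label{cc}
For a subgroup $H\le\Out(F_n)$ the following are equivalent:
\begin{enumerate}
\item $H$ is convex cocompact.
\item $H$ is stable and its infinite order elements are fully irreducible.
\item $H$ is Morse and its infinite order elements are fully irreducible.
\end{enumerate}
\end{thm}

\begin{rmk}
Theorems \ref{geod} and \ref{sub} fail for $n=2$, where transvections are Morse. Their converses fail in general, since there are loxodromic elements for $\cS$ whose centralizers are not virtually cyclic \cite{HM2}. In particular, we do not settle whether $\Out(F_n)$ has the Morse local-to-global property of \cite{RST2}.
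\end{rmk}

\subsection{Key Lemma}

Fix a probability measure $\nu$ on $\partial F$ which gives distinct masses to distinct clopen sets. Such a measure exists by the Baire category theorem. Indeed, there are countably many pairs $h\ne k$, and for each pair the equation $\nu(h)=\nu(k)$ defines a closed nowhere dense set of probability measures. Note that $\nu(h)\ne\frac12$ for all $h$, since $h\neq h^c$.

For each $\sigma\in\cS$ choose a half-space $E_\sigma\in\sigma$, and define $m_\sigma:X\to[0,\frac12]$ by
\[
m_\sigma(u)=\min\bigl(\{\nu(h)\mid h\in u\text{ crosses }E_\sigma\}\cup\{\tfrac12\}\bigr).
\]
The level set $\{m_\sigma=\frac12\}$ is $X_\sigma$. For $t<\frac12$, all points of $\{m_\sigma=t\}$ contain the same half-space, namely the unique clopen set of mass $t$. So they contain the same one-edge splitting. In either case,
\begin{equation}\label{level}
\text{each level set of }m_\sigma\text{ lies in }X_{\sigma_0}\text{ for some }\sigma_0\in\cS.
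\end{equation}

\begin{lem}[Key Lemma]\label{key}
Let $\sigma,\sigma'$ be adjacent vertices of $\cS$ and let $t,t'\le\frac12$. Put $K=\{m_\sigma\ge t\}$ and $K'=\{m_{\sigma'}\ge t'\}$. There are $1$-Lipschitz retractions $\rho:X\to K$ and $\rho':X\to K'$ and a function $\iota:X\to\bbN$ such that:
\begin{enumerate}
\item $d(\rho(u'),\rho'(u))\le d(u,u')$ for all $u\in K$ and $u'\in K'$.
\item $\iota(\rho(u))<\iota(u)$ if $u\notin K$, and $\iota(\rho'(u))<\iota(u)$ if $u\notin K'$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Section 4 to $S=\sigma\cup\sigma'$, and take $\iota$ as defined there. Let $e$ be the edge of $S$ with half-space $E_\sigma$. For an edge $f=ge$ put $\nu_f(h)=\nu(g^{-1}h)$. This makes sense because $F$ acts freely on edges.

We construct an increasing sequence of cutting rules $\chi^j$, all empty at edges outside $Fe$. Let $\chi^0$ be empty. Given $\chi^j$, write $h^j_f$ for the pieces it defines. For $f\in Fe$, obtain $\chi^{j+1}_f$ from $\chi^j_f$ by adding every clopen set $h$ such that
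\[
h\text{ crosses }f,\qquad f\text{ is not a }\chi^j\text{-cut for }h,\qquad \nu_f(h^j_f)<t.
\]

We check that $\chi^{j+1}$ is a cutting rule. Condition (a) is clear. If $h$ has just been added, then $h^c\notin\chi^j_f$. Also $h^c$ is not added, since its piece has mass greater than $1-t\ge t$. This gives (b). For (c), let $h$ be newly added and let $k\subset h$ cross $f$, with $k\notin\chi^j_f$. If $k^c$ were in $\chi_f^j$, then so would be $h^c$. So $f$ is not a $\chi^j$-cut for $k$. Lemma \ref{nested}(2) gives $k^j_f\subset h^j_f$, and hence $k$ is added too.

Let $\chi$ be the union of the $\chi^j$. It is a cutting rule. Put $\rho=\Phi_\chi$.

Let $u\in X$. By Lemma \ref{pieces}(1), a half-space of $\rho(u)$ which crosses $e$ has the form $h_e$, where $h$ crosses $e$ and $e$ is not a $\chi$-cut for $h$. Since $h$ has finitely many cuts, $h_e=h^j_e$ for large $j$. As $h$ was never added at $e$, we get $\nu(h_e)\ge t$. Thus $\rho(u)\in K$.

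Let $u\in K$. By $F$-invariance, $\nu_f(h)\ge t$ whenever $h\in u$ crosses $f\in Fe$. By induction on $j$, no half-space of $u$ has a $\chi^j$-cut. So $\rho(u)=u$. On the other hand, if $u\notin K$, then some half-space of $u$ lies in $\chi^1_e$. By Proposition \ref{surgery}, $\rho$ is a $1$-Lipschitz retraction onto $K$ which satisfies (2).

Construct $\chi'$ and $\rho'=\Phi_{\chi'}$ in the same way from $\sigma'$ and $t'$. The rules $\chi$ and $\chi'$ are supported on different orbits of edges, so their union is a cutting rule. Half-spaces of points of $K$ have no $\chi$-cuts, so $\Phi_{\chi\cup\chi'}$ agrees with $\rho'$ on $K$. Likewise it agrees with $\rho$ on $K'$. Since it is $1$-Lipschitz, (1) follows.
\end{proof}

Applying $\rho$ to a geodesic of $X$, we see that any two points of a set $\{m_\sigma\ge t\}$ are joined by a geodesic inside that set.

\subsection{A retraction of the free splitting graph}

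\begin{prop}\label{retract}
Let $Y\subset X$ be a nonempty $N$-Morse subset and let $r=N(18,2)$. Suppose that $\diam(\cN_r(Y)\cap X_\sigma)\le b$ for all $\sigma\in\cS$. Then there is a $(4b+8r+2)$-Lipschitz map $c:\cS\to\cN_r(Y)$ with $d(c(\pi(y)),y)\le b$ for all $y\in Y$. In particular, for all $y,y'\in Y$,
\[
d_{\cS}(\pi(y),\pi(y'))\le d(y,y')\le(4b+8r+2)\,d_{\cS}(\pi(y),\pi(y'))+2b.
\]
\end{prop}

\begin{proof}
We first show that $m_\sigma$ attains a maximum on $\cN_r(Y)$. Fix $w_0\in X_\sigma$. Given $u\in\cN_r(Y)$, join $w_0$ to $u$ by a geodesic in $\{m_\sigma\ge m_\sigma(u)\}$, and let $u_1$ be its first vertex in $\cN_r(Y)$. By Lemma \ref{weight}(2),
\[
d(w_0,u_1)\le \tfrac1{18}d(w_0,u_1)+2d(w_0,Y)+2r+1.
\]
So $u_1$ lies in a finite set which does not depend on $u$. Since $m_\sigma(u_1)\ge m_\sigma(u)$, the maximum is attained.

Let $c(\sigma)\in\cN_r(Y)$ be a maximum point, and put $K_\sigma=\{m_\sigma\ge m_\sigma(c(\sigma))\}$. The set $K_\sigma\cap\cN_r(Y)$ lies in a level set of $m_\sigma$. So by \eqref{level},
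\begin{equation}\label{small}
\diam(K_\sigma\cap\cN_r(Y))\le b.
\end{equation}
If $y\in Y$ and $\sigma=\pi(y)$, then $m_\sigma(y)=\frac12$. Hence $y\in K_\sigma$ and $d(c(\sigma),y)\le b$.

Now let $\sigma,\sigma'$ be adjacent. Write $K=K_\sigma$, $K'=K_{\sigma'}$, $a=c(\sigma)$, $a'=c(\sigma')$ and $D=d(a,a')$. We must bound $D$, and we may assume $D>b$. With the notation of Lemma \ref{key}, define $a_j\in K$ and $a_j'\in K'$ by
\[
(a_0,a_0')=(a,a'),\qquad (a_{j+1},a'_{j+1})=(\rho(a_j'),\rho'(a_j)).
\]
By Lemma \ref{key}(1), $d(a_j,a_j')\le D$ for all $j$. It follows that
\[
d(a_j,a_{j+1})=d(\rho(a_j),\rho(a_j'))\le D.
\]
By Lemma \ref{key}(2), the number $\iota(a_j)+\iota(a_j')$ decreases strictly as long as $a_j\notin K'$. So there is a first index $j$ for which $a_j\in K'$ or $d(a,a_j)\ge2D$. For this index, $d(a,a_j)\le3D$.

We build a path $\beta=\beta_1\beta_2\beta_3$ from $a$ to $a'$. Let $\beta_1$ be a geodesic in $K$ from $a$ to $a_j$. If $a_j\in K'$, omit $\beta_2$ and let $\beta_3$ be a geodesic in $K'$ from $a_j$ to $a'$. Otherwise let $\beta_2$ be a geodesic from $a_j$ to $a_j'$, and let $\beta_3$ be a geodesic in $K'$ from $a_j'$ to $a'$. In this second case every vertex of $\beta_2$ is at distance at least $D$ from $a$. In both cases $\beta$ has length at most $3D+D+5D=9D$.

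Let $w$ be the last vertex of $\beta_1$ in $\cN_r(Y)$. By \eqref{small}, $d(a,w)\le b$, so $w\neq a'$. Let $w'$ be the next vertex of $\beta$ in $\cN_r(Y)$. If $w'$ lies on $\beta_2$, then $d(a,w')\ge D$. If it lies on $\beta_3$, then $d(w',a')\le b$ by \eqref{small}. Either way $d(w,w')\ge D-2b$. Lemma \ref{weight}(2) now gives
\[
D-2b\le \frac{9D}{18}+4r+1.
\]
Hence $D\le4b+8r+2$.
\end{proof}

\subsection{Proofs of Theorems \ref{geod} and \ref{sub}}

\begin{proof}[Proof of Theorem \ref{geod}]
Fix $x_0\in X$, and let $g,g'$ be vertices of an $N$-Morse geodesic in the Cayley graph. Segments of this geodesic are uniformly Morse \cite[Lemma 3.1]{Liu}, and the orbit map to $X$ is a quasi-isometry. So a geodesic $Y$ from $gx_0$ to $g'x_0$ is $N'$-Morse, where $N'$ depends only on $N$. By Proposition \ref{overlap1}, $Y$ satisfies the hypothesis of Proposition \ref{retract} with $b$ depending only on $N$. Hence $d_{\cS}(\pi(gx_0),\pi(g'x_0))$ is comparable to the distance from $g$ to $g'$, with multiplicative and additive errors depending only on $N$. The map $g\mapsto\pi(gx_0)$ is at bounded distance from the given orbit map.
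\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
The orbit $Y=Hx_0$ is a Morse subset of $X$. By Propositions \ref{overlap2} and \ref{retract}, the restriction of $\pi$ to $Y$ is a quasi-isometric embedding. By Theorem \ref{tran}, $H$ is finitely generated and undistorted, so its orbit map to $\cS$ is a quasi-isometric embedding. Since $\cS$ is hyperbolic, so is $H$. Thus $H$ is stable by Theorem \ref{tran}.

A stable subgroup is Morse and hyperbolic, and it has infinite index because $G$ contains $\bbZ^2$. This gives the last statement.
\end{proof}

\subsection{Proof of Theorem \ref{cc}}

Let $CV$ be projectivized Outer space and let $\overline{CV}=CV\cup\partial CV$ be its compactification. We need the following three results. They contain everything that we use about arational trees.

\begin{enumerate}
\item[(F1)] The natural coarsely equivariant Lipschitz map $\cS\to\cF$ sends each geodesic to within a uniform Hausdorff distance of a geodesic joining the images of its endpoints \cite{KR}.
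\item[(F2)] If a sequence in $CV$ converges to an arational tree, then its projection to $\cF$ converges to a point of $\partial\cF$ \cite{BR,Ham}.
\item[(F3)] There is a $G$-equivariant Borel map $\Theta$ which assigns to each non-arational tree in $\partial CV$ a nonempty finite set of conjugacy classes of proper nontrivial free factors \cite{Rey,Hor}.
\end{enumerate}

The last step of the proof follows the way Horbez combines (F3) with a measure in \cite{Hor}.

\begin{proof}[Proof of Theorem \ref{cc}]
$(1)\Rightarrow(2)$ Stability is proved in \cite{ADT}. An infinite order element of $H$ has unbounded orbits in $\cF$, so it is fully irreducible.

$(2)\Rightarrow(3)$ This follows from Theorem \ref{tran}.

$(3)\Rightarrow(1)$ The group $H$ contains no nontrivial power of a transvection, so it has infinite index. Fix a Cayley graph of $H$ and a vertex $o\in\cF$. By Theorem \ref{sub} and (F1), there is a constant $C$ such that
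\begin{equation}\label{align}
d_{\cF}(xo,yo)+d_{\cF}(yo,zo)\le d_{\cF}(xo,zo)+C
\end{equation}
whenever $y$ lies on a geodesic of $H$ from $x$ to $z$.

Suppose that only finitely many $g\in H$ satisfy $d_{\cF}(o,go)\le C+1$. Then there is an integer $\ell$ such that the endpoints of each geodesic of length $\ell$ in $H$ have images more than $C+1$ apart. By \eqref{align} and induction, the endpoints of a geodesic of length $j\ell$ have images at least $j$ apart. So $H$ is convex cocompact.

Suppose instead that there are infinitely many such $g$. By \eqref{align}, the geodesics $[1,g]$ have images of diameter at most $R=4C+2$ in $\cF$. Let $\Omega$ be the compact space of geodesics $\gamma:\bbZ\to H$ with $\gamma(0)=1$ whose image in $\cF$ has diameter at most $R$. Centering the segments $[1,g]$ and taking a limit, we see that $\Omega\neq\emptyset$.

Define a homeomorphism $\Psi$ of $\Omega\times\overline{CV}$ by
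\[
\Psi(\gamma,T)=\bigl(\gamma(1)^{-1}\gamma(\,\cdot+1),\ \gamma(1)^{-1}T\bigr).
\]
Fix $T_0\in CV$. The set $\{(\gamma,\gamma(j)T_0)\mid\gamma\in\Omega,\ j\in\bbZ\}$ is $\Psi$-invariant. Let $Q$ be the intersection of its closure with $\Omega\times\partial CV$. Then $Q$ is compact and $\Psi$-invariant. It is nonempty because $G$ acts properly on $CV$. If $(\gamma,T)\in Q$, then $T$ is a limit of points of $CV$ with bounded projection to $\cF$. So $T$ is not arational by (F2).

Choose a $\Psi$-invariant probability measure on $Q$. The map $(\gamma,T)\mapsto\Theta(T)$ takes countably many values, so one of its fibers has positive measure. By Poincar\'e recurrence, there is a point $(\gamma,T)\in Q$ with
\[
\gamma(j)^{-1}\Theta(T)=\Theta(T)
\]
for infinitely many $j$. Thus the stabilizer of $\Theta(T)$ in $H$ is infinite, and so it contains an element of infinite order. A power of this element fixes the conjugacy class of a proper nontrivial free factor. This contradicts (3).
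\end{proof}

\end{document}
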